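# A MINIMAX THEORY OF PARTIALLY LINEAR MODELS FOR MASSIVE HETEROGENEOUS DATA

Claude

*Autonomous unpublished manuscript*

We consider $s$ sub-populations of size $n$ that share the coefficient of a partially linear model and nothing else. Each has its own nonparametric component, its own regression of the linear covariate, and its own design density on $[0,1]^d$. The two functions are Hölder of orders $\alpha$ and $\gamma$, and the density is only bounded away from zero and infinity. For all $n\ge2$, $s$, $d$, $\alpha$ and $\gamma$, we show that the minimax rate for the common coefficient is
$$(sn)^{-1/2}\vee\big(s^{\rho}n^{\alpha+\gamma+\rho}\big)^{-1/(d+2\rho)},\qquad \rho=(\alpha\wedge1)+(\gamma\wedge1).$$
This holds up to constants when $\alpha,\gamma\le1$. Otherwise it holds up to a subpolynomial factor, whose logarithm we determine in order of magnitude unless $s$ is superexponential in $n$. An estimator obeying the oracle rule exists if and only if $s=o(n^{2(\alpha+\gamma)/d-1})$. The case $s=1$ gives the minimax rate of the classical partially linear model with unknown design, which can be polynomially slower than the rate with known design. The theory also yields the largest number of splits for which divide-and-conquer estimation of the coefficient can be root-$N$ consistent.

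## 1. Introduction.

This paper determines how accurately one can estimate an effect that is shared by many heterogeneous sub-populations. We observe $s$ independent samples of size $n$, and write $N=ns$. The $j$th sample satisfies
$$Y=X\beta+f_j(Z)+\varepsilon,\qquad X=g_j(Z)+\eta,\tag{1.1}$$
where $E[\varepsilon\mid X,Z]=0$, $E[\eta\mid Z]=0$, and $Z\in[0,1]^d$ has density $p_j$. The scalar $\beta$ is the commonality. The unknown functions $(f_j,g_j,p_j)$ are the heterogeneity, and no relation between them is assumed across $j$.

A multi-center observational study illustrates the model. Many hospitals record a treatment $X$, an outcome $Y$ and patient characteristics $Z$. The treatment effect is the same everywhere, but each hospital has its own patients, prescribing habits and baseline outcomes. Adding hospitals reduces variance. However, confounding must be removed inside each hospital, and the resulting biases need not cancel.

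Zhao, Cheng and Liu (2016) asked how fast $s$ may grow before the commonality can no longer be estimated as if the heterogeneity were known. They called this property the *oracle rule*. In their model the nonparametric part is common and the linear part is heterogeneous, and they gave sufficient conditions on $s$ for averaged kernel ridge regression. Wang et al. (2019) treated additive components. For homogeneous data, Zhang et al. (2015) bounded the admissible number of splits, and Shang and Cheng (2017) and Liu et al. (2018) obtained sharp or nearly sharp bounds. All these limits concern particular algorithms, and linear heterogeneity can in fact be projected out exactly. We exchange the roles of the two components, which leads to a limit that binds every estimator. Model (1.1) is thus a version of the problem of Neyman and Scott (1948) with infinite-dimensional incidental parameters; see Duan et al. (2022) for finite-dimensional ones.

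To our knowledge, the minimax rate in (1.1) was not known in general even for $s=1$. Let $f_j$ and $g_j$ have smoothness $\alpha$ and $\gamma$, and put
$$\kappa=\alpha+\gamma,\qquad \rho=(\alpha\wedge1)+(\gamma\wedge1).$$
Root-$n$ estimation goes back to Robinson (1988), and series estimators achieve it when $\kappa>d/2$ (Donald and Newey, 1994). For $\kappa<d/2$, the rate $n^{-2\kappa/(d+2\kappa)}$ is attainable if the design density is known or can be estimated well (Robins et al., 2008, 2009; Kennedy et al., 2024). Differencing close pairs attains it without any such knowledge, but only if $\alpha,\gamma\le1$ (Robins et al., 2008). Hu and Simchi-Levi (2026) study a different, structure-agnostic formulation.

Our answer is governed by one number,
$$\tau=s\,n^{1-2\kappa/d}=Nn^{-2\kappa/d}.\tag{1.2}$$
The oracle rule is achievable exactly when $\tau\to0$, and the root-$N$ rate exactly when $\tau$ is bounded. For large $\tau$, the minimax risk exceeds $N^{-1/2}$ by the factor $\tau^{d/(2d+4\rho)}$. If $\alpha\vee\gamma>1$, there is a further factor $\exp\{-\Theta(\sqrt{\log\tau})\}$. Smoothness beyond the Lipschitz class therefore moves the threshold, but it does not change the exponent of $s$ past the threshold.

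The closest earlier work concerns a different functional in a single population. Aronow and Lopatto (2026) identify, up to a subpolynomial factor, the minimax rate for a constant conditional variance under rough random design. Their lower bound randomizes the design density together with the regression function, as in Robins et al. (2009), and matches moments on clusters of growing size. We use that idea. Correcting a close pair by a polynomial fitted at a coarser scale was proposed for variance estimation by Dobriban et al. (2026). Estimating an inverse Gram matrix by a product of independent factors comes from the theory of higher order influence functions (Robins et al., 2008). We use both devices in our estimator.

The main technical contribution is the lower bound, which must handle unequal smoothness and hold uniformly in $(n,s)$. Instead of comparing two mixtures, we construct a continuous path of priors whose motion cancels the score for $\beta$. The cancellation is local and holds at every parameter value. The remaining Fisher information is then bounded by orthogonality, with no cluster expansion, Poissonization or normalization error.

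Section 2 collects analytic tools. Section 3 describes the estimator and states the main theorems. Section 4 works out three regimes, Section 5 treats divide-and-conquer estimation, and Section 6 contains the proofs.

**Notation:** The positive constants $c,C$ depend only on $d,\alpha,\gamma$ and the constants $H,\bar p$ of Section 3.1, and may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\|\nu\|$ for the total variation norm of a signed measure, and $\operatorname{per}$ for the permanent of a matrix. A dyadic number has the form $2^{-k}$ with $k\ge0$ an integer.

## 2. Preliminaries.

This section fixes the function classes and proves two elementary results about signed measures.

**Definition 2.1.** Let $\alpha>0$ and $q=\lceil\alpha\rceil-1$. The norm $\|f\|_\alpha$ is the sum of the supremum norms of the partial derivatives of $f$ of order at most $q$ and the $(\alpha-q)$-Hölder seminorms of those of order $q$.

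We use the product inequality $\|f\tilde f\|_\alpha\le C\|f\|_\alpha\|\tilde f\|_\alpha$. We also use two facts about polynomials of bounded degree on a cube of side $\ell$. Their supremum norm is comparable to their normalized $L_2$ norm, and their Lipschitz constant is at most $C/\ell$ times their supremum norm.

**Lemma 2.2.** Let $D\ge1$ be an integer and $0<\epsilon\le1$. There are signed measures $\lambda_*,\lambda_0,\dots,\lambda_D$ on $[0,\epsilon]$, each of norm at most $(4e/\epsilon)^D$, such that for every polynomial $P$ of degree at most $D$, $\int P\,d\lambda_*=P(1)$ and $\int P\,d\lambda_k$ is the coefficient of order $k$ of $P$.

*Proof.* Interpolate at the points $j\epsilon/D$, $0\le j\le D$. The absolute values of the coefficients of the $j$th Lagrange polynomial sum to at most $(2D/\epsilon)^D/\{j!(D-j)!\}$. These bounds sum over $j$ to $(4D/\epsilon)^D/D!\le(4e/\epsilon)^D$. □

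The next proposition shows that a *signed* rule for moving between parameter values can be followed, for a short time, by *positive* measures.

**Proposition 2.3.** Suppose that each element $\mathsf m$ of a measurable space maps a set $\mathcal S$ into itself, and let $\nu\ne0$ be a finite signed measure on that space. There are finite positive measures $\pi_\beta$ on $\mathcal S$, for $0\le\beta\le1/(4\|\nu\|)$, that are continuously differentiable in total variation and satisfy
$$\frac{d}{d\beta}\int F\,d\pi_\beta=-\iint F(\mathsf m\omega)\,\nu(d\mathsf m)\,\pi_\beta(d\omega)\tag{2.1}$$
for every bounded measurable $F$.

*Proof.* Write $\nu=\|\nu\|\,\varsigma\bar\nu$, where $\bar\nu$ is a probability measure and $\varsigma=\pm1$. Fix $\omega_0\in\mathcal S$, and let the sequence $(\mathsf m_1,\dots,\mathsf m_k)$ represent the point $\mathsf m_k\cdots\mathsf m_1\omega_0$. Measurability on $\mathcal S$ is understood through these sequences. With respect to $\sum_{k\ge0}\bar\nu^{\otimes k}$, give $\pi_\beta$ the density
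$$2^{-k}\sum_{j=0}^k\frac{(-2\beta\|\nu\|)^j}{j!}\prod_{i=k-j+1}^k\varsigma(\mathsf m_i).$$
It lies between $2^{-k}(2-\sqrt e)>0$ and $2^{-k}\sqrt e$. Its derivative in $\beta$ vanishes for $k=0$. For $k\ge1$, the derivative is $-\|\nu\|\varsigma(\mathsf m_k)$ times the density at $(\mathsf m_1,\dots,\mathsf m_{k-1})$. This is (2.1). □

## 3. Heterogeneous Data: Aggregation of the Common Effect.

Section 3.1 gives the assumptions and the estimator. Sections 3.2 and 3.3 state the minimax rate and the exact condition for the oracle rule. Section 3.4 describes the least favorable path behind both lower bounds.

### 3.1. *Method and Assumptions.*

Fix $H\ge5$ and $\bar p>1$.

**Assumption 3.1** (Moment Condition). $E[\varepsilon^2\mid X,Z]\le H$, $E[\eta^4\mid Z]\le H$ and $E[\eta^2\mid Z]\ge1/H$.

**Assumption 3.2** (Smoothness Condition). $\|f_j\|_\alpha\le H$ and $\|g_j\|_\gamma\le H$.

**Assumption 3.3** (Design Condition). $1/\bar p\le p_j\le\bar p$ on $[0,1]^d$.

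Let $\mathcal P_\beta$ be the set of laws of $(Z,X,Y)$ that satisfy (1.1) and these assumptions. The minimax risk is defined by
$$\mathfrak R(n,s)^2=\inf_{\widehat\beta}\ \sup_{|\beta|\le1}\ \sup_{P_1,\dots,P_s\in\mathcal P_\beta}E(\widehat\beta-\beta)^2,$$
where $\widehat\beta$ is any function of all $N$ observations and their sub-population labels.

Let $\mathcal V$ be the space of polynomials of degree less than $\alpha\vee\gamma$, and let $M=\dim\mathcal V$. Choose small cubes $B_1,\dots,B_M\subset[0,1]^d$ around a unisolvent set for $\mathcal V$. Interpolation at any nodes $\zeta_i\in B_i$ is then unique, with uniformly bounded Lagrange polynomials.

The estimator has two dyadic tuning parameters $t\le\ell\le1$. Let $m\ge0$ be the least integer with $(1-\bar p^{-4})^m\le\ell^{\alpha\vee\gamma}$, and put $n_1=2+2(M+m)$. Assuming $n\ge2n_1$, set $h=1/\lfloor(n/2n_1)^{1/d}\rfloor$.

1. In each sub-population, cut $[0,1]^d$ into cells of side $h$. Split the observations in each cell, in the order of their indices, into groups of size $n_1$, and discard the remainder. Rescale the cell to $[0,1]^d$, and write $\zeta$ for the rescaled covariate.

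2. The first two members of a group form its *pair*. The others form two auxiliary samples, each with $M$ *anchors* and $m$ further observations. The group is *active* if the pair lies in one dyadic cube of side $t$ and the $i$th anchor of each auxiliary sample lies in $B_i$ for all $i$.

3. In an active group, let $B$ be the dyadic cube of side $\ell$ containing the pair, and let $\mathcal K$ be the reproducing kernel of $\mathcal V$ in $L_2(B,d\zeta)$. Take a response $W$ and an auxiliary sample $a\in\{1,2\}$. Let $P_0\in\mathcal V$ interpolate $W$ at the anchors. Using the further observations $(\zeta'_k,W'_k)$, define
$$P_k=P_{k-1}+\bar p^{-2}\,1\{\zeta_k'\in B\}\{W_k'-P_{k-1}(\zeta_k')\}\,\mathcal K(\zeta_k',\cdot),\qquad 1\le k\le m,\tag{3.1}$$
and put $\Delta_aW=W_1-W_2-\{P_m(\zeta_1)-P_m(\zeta_2)\}$.

4. Summing over the active groups of all sub-populations, set
$$\widehat\beta=\frac{\sum\Delta_1X\,\Delta_2Y}{\sum\Delta_1X\,\Delta_2X},\tag{3.2}$$
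truncated to $[-1,1]$. Take $\widehat\beta=0$ if the denominator vanishes.

Each sub-population has to report only two numbers. The iteration (3.1) works at a scale where there are usually no observations, so it is very noisy. Its mean is accurate, however, and its noise enters $\Delta_aW$ only after multiplication by $t/\ell$.

### 3.2. *Non-Asymptotic Bounds for the Minimax Risk.*

With $\tau$ as in (1.2), write $\bar\tau=1\vee\tau$ and
$$r_{n,s}=N^{-1/2}\,\bar\tau^{\,d/(2d+4\rho)}=N^{-1/2}\vee\big(s^\rho n^{\kappa+\rho}\big)^{-1/(d+2\rho)}.$$

**Theorem 3.1.** Let $n\ge2$ and $s\ge1$.

(i) If $\alpha\vee\gamma\le1$, then $c\,r_{n,s}\le\mathfrak R(n,s)\le C\,r_{n,s}$.

(ii) If $\alpha\vee\gamma>1$, then
$$c\,r_{n,s}\exp\big(-C\sqrt{\log\bar\tau}\big)\le\mathfrak R(n,s)\le C\,r_{n,s}\exp\big\{-c\big(\sqrt{\log\bar\tau}\wedge n\big)\big\}.$$

In particular, $\mathfrak R(n,s)=O(N^{-1/2})$ if and only if $\tau=O(1)$.

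The upper bounds are attained by (3.2), or by plain differencing when $n<4+4M$. The lower bounds hold even if $X$ and $Y$ are binary. Since any $\bar p>1$ is allowed, they also hold when all design densities are within any fixed tolerance of the uniform density.

**Remark 3.1.** If $\log s\le n^2$, both exponents in (ii) have order $\sqrt{\log\bar\tau}$. The subpolynomial factor is thus a feature of the problem. We do not determine the constant in its exponent, nor its order for larger $s$. The tuning uses $\alpha$, $\gamma$ and the class constants, and we do not study adaptation.

### 3.3. *The Oracle Rule.*

An oracle who knows $E[Y\mid Z]$ and $E[X\mid Z]$ in every sub-population can regress one residual on the other. This gives
$$\widehat\beta_{or}=\beta+\sum_{i=1}^N\eta_i\varepsilon_i\Big/\sum_{i=1}^N\eta_i^2.$$
An estimator *obeys the oracle rule* if $\sqrt N(\widehat\beta-\widehat\beta_{or})\to0$ in probability, uniformly over $|\beta|\le1$ and $P_1,\dots,P_s\in\mathcal P_\beta$.

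**Theorem 3.2.** Consider any sequence of $(n,s)$ with $N\to\infty$. An estimator obeying the oracle rule exists if and only if $\tau\to0$, that is,
$$s=o\big(n^{2\kappa/d-1}\big),\quad\text{or equivalently}\quad s=o\big(N^{1-d/(2\kappa)}\big).$$

Sufficiency follows from the series argument of Donald and Newey (1994). The new part is that no procedure does better, even by a slowly growing factor.

### 3.4. *Least Favorable Designs.*

If the prior on $f_j$ could depend on the design, it could hide $\beta$ by letting $f_j$ interpolate $-\beta X$ at the design points. This would fail only where design points are unusually close. A prior cannot depend on the design, but a posterior does when $p_j$ and $g_j$ are random. Dependence on the positions $Z_i$ can be routed through $p_j$, which need not be smooth. Dependence on the values $X_i$ must be routed through $g_j$. For a pair at relative distance $t$, the two interpolations together cost $t^{-\rho}$.

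The next result makes this precise for clusters of up to $K$ points, with $T$ in the role of $1/t$.

**Proposition 3.3.** Let $K\ge1$ be an integer, $T\ge1$, $L\ge2\vee\log T$ and $0<\mu\le1$. If $K\ge2$, assume that $\mu L^{1+d/\rho}\le1$. There are mixtures $\mathbb Q_\beta$ of laws $P^{\otimes n}$ with $P\in\mathcal P_\beta$, indexed by
$$0\le\beta\le\beta_0:=C^{-K}(\mu/n)^{\kappa/d}T^{-\rho},$$
whose densities are continuously differentiable in $\beta$ and whose Fisher information is at most
$$\mathcal I:=Cn\big[T^{-d}1\{K\ge2\}+(C\mu)^KT^{2\rho}\big].$$
Every law $P$ used has $X\in\{0,1\}$, $Y\in\{-1,1\}$ and $|E[Y\mid X,Z]|\le1/2$.

## 4. Examples.

We specialize Theorem 3.1 to three regimes.

### 4.1. *Example I: A Single Population.*

**Corollary 4.1.** Let $s=1$. If $\kappa\ge d/2$, then $\mathfrak R(n,1)\asymp n^{-1/2}$. If $\kappa<d/2$, then as $n\to\infty$,
$$\mathfrak R(n,1)\asymp n^{-(\kappa+\rho)/(d+2\rho)}\times\begin{cases}1,&\alpha\vee\gamma\le1,\\ \exp\{-\Theta(\sqrt{\log n})\},&\alpha\vee\gamma>1.\end{cases}$$

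The exponent for a known design exceeds this one by
$$\frac{2\kappa}{d+2\kappa}-\frac{\kappa+\rho}{d+2\rho}=\frac{(\kappa-\rho)(d-2\kappa)}{(d+2\kappa)(d+2\rho)}.$$
Ignorance of the design therefore has a polynomial cost whenever $\rho<\kappa<d/2$. For $d=10$ and $\alpha=\gamma=2$, the minimax exponent is $3/7$, against $4/9$ for a known design.

### 4.2. *Example II: Sub-Populations of Bounded Size.*

**Corollary 4.2.** For fixed $n\ge2$ and $s\to\infty$, $\mathfrak R(n,s)=s^{-\rho/(d+2\rho)+o(1)}$.

This is the setting of Neyman and Scott. The coefficient is consistently estimable, but never at the parametric rate. For $d=1$ and $\alpha,\gamma\ge1$, the exponent is $2/5$, however smooth the functions are.

### 4.3. *Example III: Twice Differentiable Components.*

Let $\alpha=\gamma=2$. For $d=1$, the oracle rule is achievable if and only if $s=o(n^7)$. For $d=5$, the condition is $s=o(n^{3/5})$. In the latter case a study with $s=n$ has minimax rate $N^{-4/9+o(1)}$, although each sub-population alone permits root-$n$ inference.

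## 5. Application to Homogeneous Data: Divide-and-Conquer.

Suppose now that $N$ observations from one law $P\in\mathcal P_\beta$ are split into $s$ subsamples $D_1,\dots,D_s$ of size $n\ge2$. A divide-and-conquer estimator has the form $\bar\beta=s^{-1}\sum_jb(D_j)$. We allow $b$ to be any measurable function, so every form of local undersmoothing or bias correction is included. Let $\mathfrak R_{\rm av}(n,s)^2$ be the minimax mean-squared error over this class of estimators.

**Proposition 5.1.** We have $\mathfrak R_{\rm av}(n,s)\ge\mathfrak R(n,s)$. Along any sequence with $N\to\infty$,
$$\mathfrak R_{\rm av}(n,s)=O(N^{-1/2})\quad\text{if and only if}\quad s=O\big(N^{1-d/(2\kappa)}\big).$$

Averaging thus pays for heterogeneity even when there is none. For $d=1$ and $\alpha=\gamma=2$, the critical number of splits is $N^{7/8}$. For comparison, the cubic spline example of Zhao, Cheng and Liu (2016) requires $s=o(N^{17/36}\log^{-6}N)$, although their result covers both components jointly and uses Sobolev classes.

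## 6. Proof of Main Results.

### 6.1. *Proof of the Upper Bounds in Theorem 3.1.*

Condition on the cell containing each observation. The groups are then independent. The members of a group are i.i.d., with a rescaled design density $p$ between $\bar p^{-2}$ and $\bar p^2$. Each sub-population discards at most $n_1h^{-d}\le n/2$ observations, so there are $G\ge N/(2n_1)$ groups. Let $\mathsf U$ and $\mathsf V$ be the contributions of one group to the numerator and denominator of (3.2). Both are zero if the group is inactive.

**Lemma 6.1.** There are constants $t_0,C_0>0$ such that, if $t\le t_0$ and $\log(1/t)\ge C_0\log^2(1/\ell)$, then
$$|E(\mathsf U-\beta\mathsf V)|\le Ct^d(\ell h)^\kappa(t/\ell)^\rho,\qquad E\mathsf V\ge ct^d,\qquad E(\mathsf U-\beta\mathsf V)^2+E\mathsf V^2\le Ct^d.$$

*Proof.* The probability of being active lies between $ct^d$ and $Ct^d$. This event is determined by the positions $\mathcal Z$ of the pair and the anchors. Fix an active value of $\mathcal Z$. In this proof, expectations from now on are conditional on $\mathcal Z$.

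Take $W=Y-\beta X$. Its regression function $v$ is a rescaled copy of $f_j$. Let $P^*\in\mathcal V$ be the Taylor polynomial of $v$ at $\zeta_1$ of degree $\lceil\alpha\rceil-1$. Then $|v-P^*|$ is at most $Ch^\alpha$ on $[0,1]^d$, at most $C(\ell h)^\alpha$ on $B$, and at most $C(th)^\alpha$ at $\zeta_1$ and $\zeta_2$.

Write $\bar P_k=EP_k$. Interpolation reproduces $P^*$, so $|\bar P_0-P^*|\le Ch^\alpha$. Let $\Pi$ be the projection onto $\mathcal V$ in $L_2(B)$, and put $\Gamma P=\Pi(\bar p^{-2}pP)$. By (3.1),
$$\bar P_k-P^*=(I-\Gamma)(\bar P_{k-1}-P^*)+\Pi\{\bar p^{-2}p\,(v-P^*)\}.$$
The operator $\Gamma$ is self-adjoint on $\mathcal V$, with spectrum in $[\bar p^{-4},1]$. Hence
$$\sup_B|\bar P_m-P^*|\le C(1-\bar p^{-4})^mh^\alpha+C(\ell h)^\alpha\le C(\ell h)^\alpha.$$
The Lipschitz bound for polynomials now gives the first of the inequalities
$$|E\Delta_aW|\le C(\ell h)^\alpha(t/\ell)^{\alpha\wedge1},\qquad |E\Delta_aX|\le C(\ell h)^\gamma(t/\ell)^{\gamma\wedge1}.\tag{6.1}$$
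The second follows in the same way.

Since $|\mathcal K|\le C\ell^{-d}$ on $B\times B$, iterating (3.1) gives $E\sup_B|P_m|^2\le C(C\ell^{-d})^{2m}$ for either response. We have $m=0$ if $\ell=1$, and $m\le C\log(1/\ell)$ otherwise. For $C_0$ large, it follows that
$$E\{P_m(\zeta_1)-P_m(\zeta_2)\}^2\le C(t/\ell)^2(C\ell^{-d})^{2m}\le C.\tag{6.2}$$

The pair and the two auxiliary samples are conditionally independent, and $E[\eta\varepsilon\mid Z]=0$. Moreover, $\Delta_a$ is linear in the response. Therefore
$$E(\mathsf U-\beta\mathsf V)=E\Delta_1X\cdot E\Delta_2W,\qquad E\mathsf V=E\eta_1^2+E\eta_2^2+E\Delta_1X\cdot E\Delta_2X.$$
By (6.1), the last product is at most $Ct^{2(\gamma\wedge1)}\le1/H$ in absolute value if $t_0$ is small. The same independence, (6.2) and Assumption 3.1 bound both second moments by $C$. Integrating over $\mathcal Z$ proves the lemma. □

By Chebyshev's inequality, the denominator of (3.2) is at least $cGt^d$ except with probability $C/(Gt^d)$. On the exceptional event the truncation bounds the loss by 4. Thus
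$$E(\widehat\beta-\beta)^2\le C(\ell h)^{2\kappa}(t/\ell)^{2\rho}+C/(Gt^d).$$
Using $h^d\le Cn_1/n$, we obtain
$$N\,E(\widehat\beta-\beta)^2\le Cn_1^{1+2\kappa/d}\big\{\bar\tau\,\ell^{2(\kappa-\rho)}t^{2\rho}+t^{-d}\big\}.\tag{6.3}$$

Suppose that $n\ge4+4M$. Put $u=0$ if $\kappa=\rho$, and $u=\lfloor c_0(\sqrt{\log\bar\tau}\wedge n)\rfloor$ otherwise. Let $\ell=2^{-u}$, and let $t$ be the largest dyadic number not exceeding $t_0\{\bar\tau\ell^{2(\kappa-\rho)}\}^{-1/(d+2\rho)}$. We have $n_1\le C(1+u)$ and $u\le u^2\le c_0^2\log\bar\tau$. For small $c_0$, these imply $n\ge2n_1$ and $\bar\tau\ell^{2(\kappa-\rho)}\ge\bar\tau^{1/2}$. They also imply $t\le\ell$ and the conditions of Lemma 6.1. The right side of (6.3) is then at most
$$C(1+u)^C\big\{\bar\tau\,4^{-u(\kappa-\rho)}\big\}^{d/(d+2\rho)},$$
which gives both upper bounds.

If $2\le n<4+4M$, use the first two observations of each sub-population as a group, with $h=\ell=1$, no auxiliary samples and $P_m=0$. Then (6.1), and hence (6.3), still hold. Since $n$ is bounded, this suffices. □

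### 6.2. *A Separated Representation of the Identity Matrix.*

Let $I=[-1,1]^d$. Fix a smooth function $\chi$ supported in $I$ with $\sum_{k\in\mathbb Z^d}\chi(\cdot-k)^2=1$.

**Lemma 6.2.** Let $k\ge1$, $L\ge2$ and $0<T\le e^L$. There are functions $\delta_i=\delta_i(\zeta_1,\dots,\zeta_k)\in[0,1]$ and a signed measure $\nu_k$ on tuples of functions $(A_1,\dots,A_k,\phi,\psi)$ with the following properties.

(a) $|A_j|\le1$ on $I$, $\|\phi\|_\gamma\le1$, $\|\psi\|_\alpha\le1$, and $\phi,\psi$ vanish outside $I$.

(b) $\|\nu_k\|\le C^kL^{k-1}T^\rho/(k-1)!$.

(c) For distinct $\zeta_1,\dots,\zeta_k\in I$ and all $i,i'$,
$$\int\operatorname{per}[A_j(\zeta_l)]_{j,l}\ \phi(\zeta_i)\psi(\zeta_{i'})\,d\nu_k=1\{i=i'\}\,\chi(\zeta_i)^2(1-\delta_i).$$

(d) If the $\zeta_l$ are independent with densities bounded by $C$, then $E\delta_i\le C^kL^{k-1}T^{-d}$. If $k=1$ and $T\ge1$, then $\delta_1=0$.

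*Proof.* Put $\varphi_\alpha(x)=x$ if $\alpha\ge1$ and $\varphi_\alpha(x)=\sin x$ if $\alpha<1$. Define $\varphi_\gamma$ likewise. With $\xi\sim N(0,I_d)$ and $u>0$, let
$$\Phi_u(\zeta,\zeta';v,v')=c_1\,E\big[\varphi_\gamma\big(u\xi^T(v-\zeta')\big)\,\varphi_\alpha\big(u\xi^T(v'-\zeta')\big)\big]\,e^{-u^2|\zeta-\zeta'|^2/2}.$$
This vanishes if $v=\zeta'$ or $v'=\zeta'$. At $v=v'=\zeta$ it equals $c_1\varkappa(u|\zeta-\zeta'|)$, where $\varkappa(x)e^{x^2/2}$ is one of the nonnegative functions $x^2$, $x^2e^{-x^2/2}$ and $(1-e^{-2x^2})/2$. Choose $c_1$ so that $c_1\varkappa(x)/x$ is a probability density on $(0,\infty)$. Let $\Theta_1,\Theta_2,\dots$ be independent with this density, which has moments of all orders.

Let $\mathcal U=\{(u_2,\dots,u_k)\in(0,\infty)^{k-1}:\prod_l(1\vee u_l)\le T\}$, and define
$$\Psi(\zeta_1,\dots,\zeta_k;v,v')=\chi(v)\chi(v')\int_{\mathcal U}\prod_{l=2}^k\Phi_{u_l}(\zeta_1,\zeta_l;v,v')\frac{du_l}{u_l}.$$
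This function is symmetric in $\zeta_2,\dots,\zeta_k$. Sum it over all permutations of $(\zeta_1,\dots,\zeta_k)$, with $(v,v')=(\zeta_i,\zeta_{i'})$. A term vanishes unless $i=i'$ and $\zeta_i$ is placed first. The sum is therefore $(k-1)!$ times the right side of (c), with
$$\delta_i=P\Big\{\prod_{l\ne i}\Big(1\vee\frac{\Theta_l}{|\zeta_i-\zeta_l|}\Big)>T\Big\}.$$

We next separate the variables. By linearity or the addition formula for the sine, $\varphi_\alpha(u\xi^T(v'-\zeta'))$ is a sum of two products $A(\zeta')\psi(v')$. On $I$, each satisfies
$$\sup|A|\cdot\|\psi\|_\alpha\le C(1+|\xi|)^2\min(u,u^{\alpha\wedge1}).$$
The same holds for $\gamma$. The Gaussian factor in $\Phi_u$ equals $E\cos(u\xi'^T(\zeta-\zeta'))$ for another standard normal vector $\xi'$. It is thus an average of sums of two products of functions bounded by 1.

Multiply these expansions, apply the product inequality, and normalize each function. This gives
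$$\Psi=\int\prod_jA_j(\zeta_j)\,\phi(v)\psi(v')\,d\nu'$$
for tuples satisfying (a), which are indexed by finitely many real and discrete parameters. On $\mathcal U$ we have $1\le T^{\rho+1/L}\prod_l(1\vee u_l)^{-\rho-1/L}$. Hence
$$\|\nu'\|\le C^k\int_{\mathcal U}\prod_{l=2}^k\min(u_l^2,u_l^\rho)\frac{du_l}{u_l}\le C^kT^{\rho+1/L}\big(\tfrac12+L\big)^{k-1}.$$
Since $T^{1/L}\le e$, the measure $\nu_k=\nu'/(k-1)!$ satisfies (b) and (c).

For (d), condition on $\zeta_i$. The variables $V_l=1\vee\Theta_l/|\zeta_i-\zeta_l|$ are independent, and $P(V_l>x)\le Cx^{-d}$. So $EV_l^{d-1/L}\le CL$. Markov's inequality with exponent $d-1/L$ gives the first claim. The second is immediate. □

### 6.3. *Proof of Proposition 3.3.*

**Step 1: The submodel.** Let $h=1/\lceil(n/\mu)^{1/d}\rceil$, so that $2^{-d}\mu\le nh^d\le\mu$. For each $\mathbf k\in\{0,\dots,1/h\}^d$, define the window $Q=h(\mathbf k+(-1,1)^d)\cap[0,1]^d$, with local coordinate $\zeta=z/h-\mathbf k$. There are at most $Cn/\mu$ windows. Each point lies in at most $2^d$ of them, and each window meets at most $3^d$ windows.

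Fix a small $\epsilon_0>0$, and put $a=\epsilon_0h^\alpha$ and $b=\epsilon_0h^\gamma$. Let $\mathcal S$ be the set of triples $(p,w,f)$ of functions of $\zeta$ that equal $(1,1,0)$ outside the interior of $I$ and satisfy
$$|p-1|\le\epsilon_0,\qquad\|w-1\|_\gamma\le b,\qquad\|f\|_\alpha\le a.$$
A parameter $\omega$ assigns a triple $(p_Q,w_Q,f_Q)\in\mathcal S$ to each window. Viewing these as functions of $z$, put $p_\omega=\prod_Qp_Q$, $w_\omega=\prod_Qw_Q$ and $f_\omega=\sum_Qf_Q$. Let $P_{\omega,\beta}$ have density proportional to
$$p_\omega(z)\,w_\omega(z)^x\,\{1+y(f_\omega(z)+\beta x)\},\qquad x\in\{0,1\},\ y\in\{-1,1\}.\tag{6.4}$$
Its normalizing constant is $\mathcal N(\omega)=2\int p_\omega(1+w_\omega)$.

Under this law, $E[Y\mid X,Z]=f_\omega(Z)+\beta X$ and $E[X\mid Z]=w_\omega/(1+w_\omega)$. The design density is proportional to $p_\omega(1+w_\omega)$. Bounded overlap gives $\|f_\omega\|_\alpha+\|w_\omega-1\|_\gamma+\sup|p_\omega-1|\le C\epsilon_0$. For small $\epsilon_0$ and $0\le\beta\le1/4$, we therefore have $P_{\omega,\beta}\in\mathcal P_\beta$ and $|E[Y\mid X,Z]|\le1/2$.

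Let $\mathcal L(\omega,\beta)$ be the product of (6.4) over $n$ observations. Put $S_i=y_i/\{1+y_i(f_\omega(z_i)+\beta x_i)\}$. Then $|S_i|\le2$, and
$$\partial_\beta\log\mathcal L=\sum_ix_iS_i=\sum_Q\sum_{i:z_i\in Q}\chi(\zeta_i)^2x_iS_i,\tag{6.5}$$
where the inner sum uses the local coordinate of $Q$.

**Step 2: The moves.** A move $\mathsf m$ consists of an integer $1\le k\le K$, a tuple $(A_1,\dots,A_k,\phi,\psi)$ as in Lemma 6.2(a), signs $e_1,\dots,e_k$, and numbers $\vartheta_0,\dots,\vartheta_3\in[0,\epsilon]$. With $\bar A=k^{-1}\sum_je_jA_j$, it maps $(p,w,f)$ to the triple given inside $I$ by
$$p'=1-\vartheta_0+\vartheta_1p\bar A,\qquad w'=1+\vartheta_0(w-1)+\vartheta_2\,b\,w\phi,\qquad f'=\vartheta_0f+\vartheta_3\,a\psi.$$
For a small constant $\epsilon$, every move maps $\mathcal S$ into itself.

Take $\nu_k$ from Lemma 6.2 with $T$ replaced by $T_k=TL^{-(k-1)/\rho}$. Take the measures of Lemma 2.2 with $D=3K$. Let $\varrho_k$ give the sign vector $e$ the weight $2^{-k}e_1\cdots e_k$. Define
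$$\nu=\frac1{ab}\sum_{k=1}^Kk^k\;\nu_k\otimes\varrho_k\otimes\lambda_*(d\vartheta_0)\otimes\lambda_k(d\vartheta_1)\otimes\lambda_1(d\vartheta_2)\otimes\lambda_1(d\vartheta_3).$$
By Lemma 6.2(b) and $k^k/(k-1)!\le C^k$,
$$ab\,\|\nu\|\le C^KT^\rho.\tag{6.6}$$

**Step 3: Cancellation of the score.** Let $F_Q(\mathsf m)$ be the factor by which $\mathcal L$ changes when $\mathsf m$ is applied in window $Q$. Writing $(p,w,f)$ for the triple in that window,
$$F_Q=\prod_{i:z_i\in Q}\frac{p'(\zeta_i)}{p(\zeta_i)}\Big(\frac{w'(\zeta_i)}{w(\zeta_i)}\Big)^{x_i}\big\{1+S_i(f'-f)(\zeta_i)\big\}.$$
Let $k_Q$ be the number of observations in $Q$, and define
$$R_Q=\sum_{i:z_i\in Q}\chi(\zeta_i)^2x_iS_i-\int F_Q\,d\nu.$$

Suppose first that $k_Q\le K$. Then $F_Q$ is a polynomial of degree at most $3K$ in each $\vartheta$. Integration against $\lambda_*$ sets $\vartheta_0=1$, which turns it into
$$\prod_i\vartheta_1\bar A(\zeta_i)\,\{1+\vartheta_2b\,x_i\phi(\zeta_i)\}\{1+\vartheta_3a\,S_i\psi(\zeta_i)\}.$$
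The coefficient of $\vartheta_1^k\vartheta_2\vartheta_3$ vanishes unless $k=k_Q$. In that case it equals
$$ab\prod_l\bar A(\zeta_l)\sum_{i,i'}x_iS_{i'}\phi(\zeta_i)\psi(\zeta_{i'}).$$
Also $\int\prod_l\bar A(\zeta_l)\,d\varrho_k=k^{-k}\operatorname{per}[A_j(\zeta_l)]$. Lemma 6.2(c) now gives, almost surely,
$$R_Q=\sum_{i:z_i\in Q}\chi(\zeta_i)^2\,\delta_i\,x_iS_i\qquad\text{if }k_Q\le K.\tag{6.7}$$
In particular, $R_Q=0$ if $k_Q\le1$.

Suppose next that $k_Q>K$. The measure $\lambda_1$ has total mass zero. Inside the integral we may therefore replace $F_Q$ by its mixed difference between $(\vartheta_2,\vartheta_3)$ and $(0,0)$. Each factor of $F_Q$ is bounded, so $|\partial_{\vartheta_2}\partial_{\vartheta_3}F_Q|\le ab\,C^{k_Q}$. By (6.6),
$$|R_Q|\le C^{K+k_Q}T^\rho\qquad\text{if }k_Q>K.\tag{6.8}$$

Finally, under $P_{\omega,\beta}^{\otimes n}$ and given all $(z_i,x_i)$, the $S_i$ are independent and centered. The conditional mean of $F_Q$ then does not depend on $\vartheta_3$, so it integrates to zero against $\lambda_1$. Hence $R_Q$ is conditionally centered for every $k_Q$. It involves only the responses in $Q$, so $R_Q$ and $R_{Q'}$ are uncorrelated when the windows are disjoint.

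**Step 4: The path of priors.** Apply Proposition 2.3 to $\nu$, and let $\Pi_\beta$ be the product of the measures $\pi_\beta$ over all windows. By (6.6), this is defined for $0\le\beta\le\beta_0$, and we may assume $\beta_0\le1/4$. Put $q_\beta=\int\mathcal L(\omega,\beta)\,d\Pi_\beta(\omega)$. The product rule, (2.1) and (6.5) give
$$\partial_\beta q_\beta=\int\mathcal L(\omega,\beta)\sum_QR_Q\,d\Pi_\beta(\omega).$$
Since each $R_Q$ is centered, the total mass of $q_\beta$ does not depend on $\beta$.

Let $\mathbb Q_\beta$ be its normalization. This is exactly the mixture of $P_{\omega,\beta}^{\otimes n}$ under the prior proportional to $\mathcal N(\omega)^nd\Pi_\beta(\omega)$. Its score is the posterior mean of $\sum_QR_Q$. By Jensen's inequality and Step 3, its Fisher information is at most
$$3^d\sup_\omega\sum_QE_{\omega,\beta}R_Q^2.\tag{6.9}$$

We have $P_{\omega,\beta}^{\otimes n}(k_Q=k)\le(C\mu)^k/k!$. Given $k_Q=k$, the local coordinates are independent with bounded densities. By (6.7) and Lemma 6.2(d), the values $2\le k\le K$ contribute to $ER_Q^2$ at most
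$$\sum_{k=2}^K\frac{(C\mu)^k}{k!}\,k^2L^{(1+d/\rho)(k-1)}T^{-d}\le C\mu\,T^{-d}\,1\{K\ge2\}.$$
Here we used $\mu L^{1+d/\rho}\le1$. By (6.8), the values $k>K$ contribute at most $(C\mu)^{K+1}T^{2\rho}$. There are at most $Cn/\mu$ windows, so (6.9) is at most $\mathcal I$. □

### 6.4. *Proof of the Lower Bounds in Theorem 3.1.*

Draw the parameter independently in each sub-population. The data then have law $\mathbb Q_\beta^{\otimes s}$, which is a mixture over $\mathcal P_\beta^s$ with Fisher information at most $s\mathcal I$. Integrating along the path and applying the Cauchy–Schwarz inequality gives
$$\mathrm{TV}\big(\mathbb Q_0^{\otimes s},\mathbb Q_\delta^{\otimes s}\big)\le\tfrac12\delta\sqrt{s\mathcal I},\qquad0\le\delta\le\beta_0.\tag{6.10}$$
Le Cam's two-point bound therefore yields $\mathfrak R\ge\frac14\min\{\beta_0,(s\mathcal I)^{-1/2}\}$. Since $\sqrt Nn^{-\kappa/d}=\sqrt\tau$,
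$$\sqrt N\,\mathfrak R\ge c\min\Big\{C^{-K}\mu^{\kappa/d}T^{-\rho}\sqrt\tau,\ \big[T^{-d}1\{K\ge2\}+(C\mu)^KT^{2\rho}\big]^{-1/2}\Big\}.\tag{6.11}$$

The same two-point argument, applied to (6.4) with $(p_\omega,w_\omega,f_\omega)=(1,1,0)$, gives $\sqrt N\,\mathfrak R\ge c$. We may thus assume that $\tau$ exceeds a large constant.

If $\kappa=\rho$, take $K=T=1$, $L=2$ and $\mu=\tau^{-d/(d+2\rho)}$. Both terms in (6.11) are at least $c\tau^{d/(2d+4\rho)}$. This proves (i).

If $\kappa>\rho$, take
$$L=\log\tau,\qquad T=\tau^{1/(d+2\rho)},\qquad\mu=e^{-\sqrt L},\qquad K=\lceil2\sqrt L\rceil.$$
For large $\tau$, we have $\mu L^{1+d/\rho}\le1$ and $(C\mu)^K\le e^{-K\sqrt L/2}\le T^{-d-2\rho}$. The second term in (6.11) is then at least $T^{d/2}/\sqrt2$. The first is at least $e^{-C\sqrt L}T^{d/2}$. Since $T^{d/2}=\tau^{d/(2d+4\rho)}$, this proves (ii). □

### 6.5. *Proof of Theorem 3.2.*

**Sufficiency.** If $\tau\to0$, we can choose $h$ with $1/h$ an integer, $nh^d\to\infty$ and $Nh^{2\kappa}\to0$. For example, take $h^{2\kappa}\asymp\sqrt\tau/N$. Stack the observations into vectors in $\mathbb R^N$. Let $\Pi$ be the orthogonal projection onto the vectors that agree with a member of $\mathcal V$ on each cell of side $h$ in each sub-population. Put $\Pi^\perp=I-\Pi$ and $\widetilde\beta=X^T\Pi^\perp Y/X^T\Pi^\perp X$.

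The rank of $\Pi$ is at most $MN/(nh^d)=o(N)$, so $E|\Pi\eta|^2=o(N)$. Taylor's theorem gives $|\Pi^\perp f|^2\le CNh^{2\alpha}$ and $|\Pi^\perp g|^2\le CNh^{2\gamma}$. Now
$$X^T\Pi^\perp(Y-\beta X)=\eta^T\varepsilon-\eta^T\Pi\varepsilon+g^T\Pi^\perp\varepsilon+\eta^T\Pi^\perp f+g^T\Pi^\perp f.$$
The second and third terms have second moments $o(N)$, by conditioning on $(X,Z)$. So does the fourth, by conditioning on $Z$. The last is at most $CNh^\kappa=o(\sqrt N)$ in absolute value.

Similarly, $X^T\Pi^\perp X=|\eta|^2+o_P(N)$. Moreover, $\eta^T\varepsilon=O_P(\sqrt N)$, and $|\eta|^2\ge N/(2H)$ with probability tending to one. All these bounds are uniform over the model, so $\widetilde\beta$ obeys the oracle rule.

**Necessity.** Suppose that $\tau\ge\tau_0>0$ along a subsequence and that $\widehat\beta$ obeys the oracle rule. Apply Proposition 3.3 with $K=T=1$ and a small fixed $\mu$. Put $x=\min\{1,c\mu^{\kappa/d}\sqrt{\tau_0}\}$ and $\delta=x/\sqrt N$, so that $\delta\le\beta_0$. By (6.10),
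$$\mathrm{TV}\big(\mathbb Q_0^{\otimes s},\mathbb Q_\delta^{\otimes s}\big)\le Cx\sqrt\mu.\tag{6.12}$$

For the laws in these mixtures, the variables $\eta_i\varepsilon_i$ are bounded and centered, with variances at least $c$. By the Berry–Esseen theorem and the law of large numbers, $\sqrt N(\widehat\beta_{or}-\beta)$ is uniformly approximated by a centered normal law with variance in $[c,C]$. The same is then true of $\sqrt N(\widehat\beta-\beta)$. Consequently,
$$\mathbb Q_0^{\otimes s}(\widehat\beta\le0)\to\tfrac12,\qquad\limsup\mathbb Q_\delta^{\otimes s}(\widehat\beta\le0)\le\tfrac12-cx,$$
where $c$ does not depend on $\mu$. For small $\mu$ this contradicts (6.12). □

### 6.6. *Proof of Proposition 5.1.*

Let $\mathrm{bias}(P)$ and $\mathrm{var}(P)$ be the bias and variance of $b(D_1)$ under $P$. If $\bar\beta$ is applied to heterogeneous data with laws $P_1,\dots,P_s\in\mathcal P_\beta$, then
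$$E(\bar\beta-\beta)^2\le\frac1s\sum_{j=1}^s\Big\{\mathrm{bias}(P_j)^2+\frac{\mathrm{var}(P_j)}s\Big\}.$$
Each term in braces is the risk of $\bar\beta$ on homogeneous data from $P_j$. Hence $\mathfrak R_{\rm av}\ge\mathfrak R$. The condition $s=O(N^{1-d/(2\kappa)})$ is equivalent to $\tau=O(1)$, so necessity follows from Theorem 3.1.

Conversely, suppose that $\tau=O(1)$, which forces $n\to\infty$. Let $k=\lceil2\kappa/d\rceil$, and split one subsample into $2k$ parts of size $\lfloor n/2k\rfloor$. On each part, compute the numerator and denominator of (3.2) with $\ell=1$ and a fixed dyadic $t\le t_0$, and divide both by $n$. Call the results $(U_i,V_i)$ and $(U_i',V_i')$, for $1\le i\le k$. Lemma 6.1 gives
$$EV_i\ge c_2>0,\qquad|E(U_i-\beta V_i)|\le Cn^{-\kappa/d},\qquad\operatorname{Var}V_i+\operatorname{Var}(U_i-\beta V_i)\le C/n.$$
For the last bound, the conditional variances given the cell labels are $O(1/n)$. The conditional means change by $O(1/n)$ when one label changes, so the Efron–Stein inequality applies to them.

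Put $\widetilde V_i=V_i'\vee c_2$, $b_0=0$ and $b_i=b_{i-1}+(U_i-b_{i-1}V_i)/\widetilde V_i$. Then
$$b_i-\beta=(1-V_i/\widetilde V_i)(b_{i-1}-\beta)+(U_i-\beta V_i)/\widetilde V_i.$$
The quantities $b_{i-1}$, $(U_i,V_i)$ and $\widetilde V_i$ are independent, and $E(1-V_i/\widetilde V_i)^2\le C/n$. By induction,
$$|Eb_k-\beta|\le C\big(n^{-k/2}+n^{-\kappa/d}\big),\qquad E(b_k-\beta)^2\le C\big(n^{-1}+n^{-2\kappa/d}\big).$$
Since $n^{-k}\le n^{-2\kappa/d}=\tau/N$, the average of $b_k$ over the $s$ subsamples has mean-squared error $O(1/N)$. □
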